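# Random walks on random walks: a Brownian scaling limit in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a Poissonian field of particles move on $\mathbb Z^d$ as independent random walks, and let a further walker choose each jump according to the number of particles at its position. We prove that in dimension two this *random walk on random walks* satisfies an annealed functional central limit theorem, with a normalisation that is diffusive up to a slowly varying factor. The result holds at every density and for all elliptic, non-degenerate jump kernels of finite range. No drift is assumed, so the walker may travel at the velocity of the particles, in which case the correlations of the environment in its frame are not summable in time. The proof applies to every $d\ge2$. Within this range, non-perturbative limit theorems were previously known for $d\ge5$.

**Contents.** 1 Introduction. 2 The model and the main results. 3 Outline of the proofs of the main results. 4 Properties of the environment. 5 Regeneration of the walk. 6 Comparison of two conditioned environments.

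## 1 Introduction

A random walk in a dynamic random environment behaves like a simple random walk when the environment forgets its state quickly; see [4] and the references there. Conservative particle systems forget slowly. A density fluctuation on a region of diameter $\sqrt n$ survives for a time of order $n$, and it keeps acting on a walker that stays in the region. In dimension one, simulations and heuristics predict anomalous behaviour [2, 19].

The standard test case is the random walk on random walks (RWRW), whose environment is a Poissonian field of independent particles. Limit theorems at high or low density were obtained in [18, 16, 7, 8]. On $\mathbb Z$, monotonicity allows one to treat all densities but one [17, 12, 13]. In all these works the walker has to outrun the particles.

Bethuelsen and Völlering [5] removed this requirement in high dimensions. For every density they proved a law of large numbers when $d\ge5$. In the same range they proved a central limit theorem for projections, with a slowly varying correction, and for $d\ge9$ they obtained the usual invariance principle. They expected their approach to extend to $d\ge3$, and pointed out that $d\le2$ needs different methods.

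Dimension two is critical. The particles are recurrent, the correlations in time decay like $1/t$, and occupation times have anomalous large deviations [14]. Logarithmic corrections to diffusivity occur in related planar models [10, 15], and a Brownian limit has been proved for one of them [1]. Those results concern incompressible drifts, for which the environment seen from the particle has an explicit invariant measure. No such measure is available for the RWRW.

Theorem 2.1 gives the Brownian scaling limit of the planar RWRW, with no assumption on the density, the strength of the interaction or the speed.

The proof measures the information that the past of the walker carries about its future. In the plane, each dyadic time scale can contribute an amount of order one. The contribution is small unless the walker meets a positive fraction of the particles in a diffusive box. This can happen at few scales only, because each occurrence reduces the rate at which new particles are met. We do not show that the contributions are summable. We show that the walker can imitate an independent copy of itself for $n$ steps at a cost of $n^{o(1)}$ in probability, and that repeated attempts then produce a regeneration.

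The decomposition of the conditioned field according to last visits goes back to [5], and the coin that hides the environment to [11]. Repeated attempts are in the tradition of couplings for chains with long memory [3, 9] and of Nummelin splitting [21].

#### Outline of the paper

Section 2 contains the model and the results. Section 3 derives the results from a regeneration theorem. Section 4 collects estimates on the environment, and Sections 5 and 6 prove the regeneration theorem.

## 2 The model and the main results

Let $Y$ be a random walk on $\mathbb Z^d$ whose step distribution has finite support and an invertible covariance matrix. It need not be centred or aperiodic. Place independent $\mathrm{Poi}(\lambda)$ numbers of particles on the sites, where $\lambda>0$, and let them move as independent copies of $Y$. Write $N_t(x)$ for the number of particles at $x$ at time $t$.

Let $\alpha(k,\cdot)$, $k\ge0$, be probability distributions on a finite set $\mathcal R\subset\mathbb Z^d$. Given the environment, the walker starts at the origin and jumps from $X_t$ to $X_t+z$ with probability $\alpha(N_t(X_t),z)$. We write $P$ for the annealed law and $\xi_t=X_t-X_{t-1}$ for the steps. We assume the following.

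- **(A1)** There are $z_0\in\mathcal R$ and $\varepsilon\in(0,1)$ such that $\alpha(k,z_0)\ge\varepsilon$ for all $k$.
- **(A2)** The covariance matrices of the $\alpha(k,\cdot)$ are bounded below by a common positive multiple of the identity.

In [5] there is one kernel for vacant sites and one for occupied sites. In that case (A1) says that their supports intersect, and (A2) that both are truly $d$-dimensional.

**Theorem 2.1.** *Let $d\ge2$ and $\lambda>0$, and let $\Sigma_n$ be the covariance matrix of $X_n$ under $P$. There is $v\in\mathbb R^d$ such that the following hold.*

*a) Under $P$, in the Skorohod topology,*
$$\Big(\Sigma_n^{-1/2}\big(X_{\lfloor nt\rfloor}-v\lfloor nt\rfloor\big)\Big)_{t\in[0,1]}\Longrightarrow (B_t)_{t\in[0,1]},$$
*where $B$ is a standard Brownian motion in $\mathbb R^d$. All moments converge as well.*

*b) For every $\theta\neq0$, the function $n\mapsto n^{-1}\,\theta\cdot\Sigma_n\theta$ is slowly varying.*

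*c) Almost surely, $|X_n-vn|\le n^{1/2+o(1)}$. In particular $X_n/n\to v$.*

The loss of memory behind this theorem holds for the full sequence of steps.

**Theorem 2.2.** *There is a stationary law $Q$ on sequences of steps, with mean $v$, that has the following property. Let $0\le a<b<1$. As $n\to\infty$, the joint law of $(\xi_t)_{t\le an}$ and $(\xi_t)_{bn<t\le n}$ approaches, in total variation, the product of its first marginal with $Q$.*

**Remark 2.1.** We do not identify the slowly varying factor. For $d=2$ we expect that it can be unbounded when $v$ equals the mean step of $Y$, but we do not prove this. The results are annealed and say nothing about $d=1$. In high dimensions, [5] also gives exponential large deviation bounds and, for $d\ge9$, a constant factor, and it does not need (A1).

## 3 Outline of the proofs of the main results

We write $|f|_r$ for the $\ell^r(\mathbb Z^d)$ norm and $\|\cdot\|_q$ for the $L^q$ norm of a random variable. The operator $\Pi$ moves a measure by one step of $Y$. Since $d\ge2$, we have $|\Pi^n\delta_o|_\infty\le C/n$ and $|\Pi^n\delta_o|_4\le Cn^{-3/4}$. Constants never depend on times, histories or directions.

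### 3.1 Histories and regeneration

Since $N$ is stationary, we may assume that $\xi_t$ is decided by $N_t(\gamma_t)$, where $\gamma_t=X_{t-1}$. At each time we toss a coin. With probability $\varepsilon$ the time is *blind* and $\xi_t=z_0$. Otherwise the walker *sees* the $k$ particles at $\gamma_t$ and jumps according to $(\alpha(k,\cdot)-\varepsilon\delta_{z_0})/(1-\varepsilon)$. Put
$$\Gamma=\{(t,\gamma_t): t\text{ is not blind}\}.$$

The *history* $h_t$ records the coins and the steps up to time $t$. For each non-blind time it also records which previously seen particles were present, and how many were seen for the first time. The latter receive new labels in random order. Let $\mathcal F_t=\sigma(h_t)$ and
$$\rho_t(x)=E[N_t(x)\mid\mathcal F_t]-\lambda .$$
We write $P_h$ for the law of the continuation of a finite history $h$, with time and position reset to zero. If $h$ is random, $P_h$ includes the average over $h$. The empty history gives $P$ and $\rho_0=0$.

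Fix $\beta\in(0,1/4]$. We measure how atypical $h$ is on the time scale $T$ by
$$V_T(h)=1\vee\max_{1\le r\le T}\,(r/T)^{\beta}\,r^{1/4}\,|\Pi^r\rho_0|_4 .$$

**Lemma 3.1.** *Let $q\ge2$, let $h$ be deterministic and put $V=V_T(h)$. Under $P_h$, for $0\le t\le2T$ and $1\le r\le 2T$,*
$$\big\|r^{1/4}|\Pi^r\rho_t|_4\big\|_q\le C_q\big(1+V\,r^{1/4}\,T^\beta(r+t)^{-1/4-\beta}\big).$$
*Under $P$, the left side and $\|N_t(\gamma_t)\|_q$ are at most $C_q$ for all $r$ and $t$.*

The proof is in Section 4. The norm $|\Pi^r\rho|_4$ decreases in $r$, so summing over dyadic $r$ gives
$$\|V_n(h_{(j-1)n})\|_q\le C_q\big(1+j^{-1/4}(T/n)^\beta V\big)\qquad\text{if } n\le T,\ (j-1)n\le T. \tag{3.1}$$
Under $P$ we have $\|V_n(h_t)\|_q\le C_q$ for all $n$ and $t$.

Let $H_j$ be the history under $P$ at a uniformly chosen time in $[0,T_j)$. Choose $T_j\to\infty$ so that the laws of the coins and steps under $P_{H_j}$ converge weakly. The limit $Q$ is stationary, and we put $v=E_Q[\xi_1]$.

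Our key result says that the walk restarts with law $Q$ at a random time.

**Theorem 3.2.** *Let $\delta\in(0,1/4]$, $\eta\in(0,1/10)$ and $K<\infty$. There is $\ell$ such that the following holds for all large $T$ and every random history $h$ with $\|V_T(h)\|_{200}\le K$.*

*Put $I=(\delta T,2\delta T]\cap\mathbb Z$ and $\vartheta=\log(1/\eta)/|I|$. For $t\in I$ there is a measure $\nu_t$ on $\mathcal R^t$, dominated by the $P_h$-law of $(\xi_1,\dots,\xi_t)$, whose mass $b_t$ satisfies*
$$b_t\ge1-\eta-\vartheta\sum_{s\in I,\,s<t}b_s.$$
*Moreover, the $P_h$-law of $(\xi_1,\dots,\xi_T)$ is within $5\eta$, in total variation norm, of*
$$\vartheta\sum_{t\in I}\nu_t\otimes\delta_{z_0}^{\otimes\ell}\otimes Q .$$

Applying this with $\delta/3$ in place of $\delta$, and using the stationarity of $Q$, gives the following.

**Corollary 3.3.** *Fix $\delta$ and $K$. As $T\to\infty$, the total variation distance between $Q$ and the $P_h$-law of $(\xi_t)_{\delta T<t\le T}$ tends to zero, uniformly over $h$ with $V_T(h)\le K$.*

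*Proof of Theorem 2.2.* Apply the corollary to $h_{\lfloor an\rfloor}$. The variables $V_n(h_{\lfloor an\rfloor})$ are tight. ∎

### 3.2 Growth of the variance

For a unit vector $\theta$, put $S_n=\theta\cdot(X_n-vn)$ and $\sigma_n^2=E_Q[S_n^2]$. All estimates below are uniform in $\theta$.

**Lemma 3.4.** *There are $\kappa\in(0,1/8]$ and $c>0$ such that $\sigma_n\ge cn^{2\kappa}$ for all $n\ge1$.*

*Proof.* Let $\phi_n(s)=E_Q[e^{isS_n}]$ and $g(N,s)=\sup_{n\ge N}|\phi_n(s)|$. Conditioning on the environment and on all steps but the last, (A2) gives $s_0>0$ and $c_0\in(0,1/2]$ with $g(1,s_0)\le1-c_0$.

Put $c=c_0/8$. We claim that, uniformly in $s$ as $N\to\infty$,
$$g(N,s)\le1-c\quad\Longrightarrow\quad g(4N,s)\le(1-c^2/20)\,g(N,s)+o(1).\tag{3.2}$$
Let $n\ge4N$ and $\eta\le c/12$. Apply Theorem 3.2 with $\beta=\delta=1/4$, $T=n$ and $h=H_j$. Here $j$ is so large that the first $n$ steps have a law within $\eta$ of $Q$. Write $g=g(N,s)$ and $\hat\nu_t=\int e^{isS_t}\,d\nu_t$. Both $t$ and $n-t-\ell$ are at least $N$ for $t\in I$, so
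$$|\phi_n(s)|\le g\,\vartheta\sum_{t\in I}|\hat\nu_t|+6\eta,\qquad |\hat\nu_t|\le\min\{b_t,\ g+\eta+1-b_t\}.$$
For the first $\lfloor c/(8\vartheta)\rfloor$ elements of $I$ we have $1-b_t\le\eta+c/8$, and hence $|\hat\nu_t|\le b_t-c/2$. Since $\vartheta\sum b_t\le1+5\eta$, this proves (3.2).

Every characteristic function satisfies $1-|\phi(s)|^2\le4(1-|\phi(s/2)|^2)$. So $g(N,s)\le1-c_0$ implies $g(N,s/2)\le1-c$. A fixed number $k$ of applications of (3.2) then gives $g(4^kN,s/2)\le1-c_0$, provided $N\ge N_0$. By induction, $g(4^{ki}N_0,2^{-i}s_0)\le1-c_0$ for all $i$. The lemma follows because $1-|\phi_n(s)|^2\le s^2\sigma_n^2$. ∎

### 3.3 Moment bounds

Mixing alone does not exclude rare large displacements, so we need a moment bound. Take $\beta=\kappa/10$ and put
$$L(n)=\max_{1\le m\le n}(n/m)^\kappa\sigma_m .$$
Then $L(m)\le(m/n)^\kappa L(n)$ for $m\le n$.

**Proposition 3.5.** *For $q>1/\kappa$ there is $A<\infty$ such that, for all $n$ and all deterministic $h$, under $P_h$,*
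$$\big\|\max_{t\le n}|S_t|\big\|_q\le A\,L(n)\,V_n(h)^5 .$$

*Proof.* We use induction on $n$ and a stopping argument in the style of Hoffmann-Jørgensen. Any bounded range of $n$ is covered by taking $A$ large.

Let $V=V_n(h)$ and $n\ge k^2$, and cover $[0,n]$ by $k$ blocks of length $n'=\lceil n/k\rceil$. Let $O_j$ be the largest displacement of $S$ in block $j$ from its value at the start of that block. The induction hypothesis and (3.1) give
$$\|O_j\|_q\le C\,A\,L(n)\big(k^{-\kappa}+j^{-5/4}k^{-\kappa/2}V^5\big),\tag{3.3}$$
where $C$ does not depend on $A$ or $k$. The sum over $j$ is at most $CAL(n)(k^{1-\kappa}+k^{-\kappa/2}V^5)$. Choosing first $k$ and then $K$ large settles the case $V\ge K$.

For $V\le K$ we choose $k$ anew. Let $J$ be the first $j\in[2,k-1]$ with $|S_{jn'}-S_{n'}|>bL(n)$, and put $J=\infty$ if there is none. Then
$$\max_{t\le n}|S_t|\le bL(n)+2\max_jO_j+\sum_j\mathbf 1_{J<j}\,O_j .$$
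By (3.3),
$$\|\max_jO_j\|_q\le CAL(n)\big(k^{1/q-\kappa}+k^{-\kappa/2}K^5\big).$$
Fix $k$ so that this is at most $AL(n)/8$.

The event $\{J<j\}$ is known at the start of block $j$. The induction hypothesis, Cauchy–Schwarz and (3.1) therefore bound the norm of the last sum by $C_{k,K}\,AL(n)\,P_h(J<\infty)^{1/(2q)}$. By Corollary 3.3 and Chebyshev's inequality,
$$P_h(J<\infty)\le k/b^2+o(1).$$
For $b$ and $n$ large, the last sum thus has norm at most $AL(n)/4$. Taking $A\ge2b$ closes the induction. ∎

Averaging over $h_t$ shows that, under $P$ and hence also under $Q$,
$$\big\|\max_{s\le m}|S_{t+s}-S_t|\big\|_q\le C_qL(m)\qquad\text{for all } t,m,q.\tag{3.4}$$

### 3.4 Proof of Theorem 2.1

Call $n$ *regular* if $L(n)\le2\sigma_n$. For fixed $j$ we have, uniformly over $\theta$ and regular $n\to\infty$,
$$\sigma_{jn}^2=(j+o(1))\,\sigma_n^2.\tag{3.5}$$
Indeed, remove the first $\lceil\delta n\rceil$ steps from each of $j$ consecutive blocks of length $n$. By (3.4), this changes each block sum by $O(\delta^\kappa\sigma_n)$ in $L^2$. By Corollary 3.3, the shortened blocks become independent in total variation. Their $L^4$ norms are $O(\sigma_n)$, so their covariances are $o(\sigma_n^2)$. Letting $\delta\to0$ gives (3.5).

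If $n$ is regular and $jn\le m<(j+1)n$, then $|\sigma_m-\sigma_{jn}|\le2\sigma_n$. For a large fixed $k$ and regular $n\ge n_0$, it follows that
$$L(kn)\le(\sqrt k+3k^\kappa)\,\sigma_n\le2\sigma_{kn}.$$
So $kn$ is regular too. A maximiser of $\sigma_m/m^\kappa$ over $m\le n_1$ is regular. By Lemma 3.4 and the bound $\sigma_m\le Cm$, it exceeds $n_0$ if $n_1$ is a large constant.

For any $J$ and all large $N$ there is therefore a regular $m$ with $N/m\in[J,kJ]$. By (3.5),
$$\sigma_{\lfloor tN\rfloor}=\big(\sqrt{tN/m}+O(1)\big)\sigma_m\qquad\text{uniformly in } t\in[0,1].$$
Letting $J\to\infty$, we obtain
$$\sup_{\theta}\sup_{t\le1}\big|\sigma_{\lfloor tN\rfloor}/\sigma_N-\sqrt t\,\big|\to0 .\tag{3.6}$$
Iterating (3.6) gives $L(m)\le C(m/N)^{2/5}\sigma_N$ for $m\le N$.

Let $\hat\Sigma_N$ be the covariance matrix of $X_N$ under $Q$, and put
$$W_N(t)=\hat\Sigma_N^{-1/2}\big(X_{\lfloor Nt\rfloor}-v\lfloor Nt\rfloor\big).$$
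Each projection of $W_N$ on a unit vector equals $S_{\lfloor Nt\rfloor}/\sigma_N$ for some $\theta=\theta_N$. By (3.4) and Kolmogorov's criterion, $W_N$ is tight under $P$, has continuous limit points, and has bounded moments of all orders.

By Theorem 2.2 and (3.6), a limit point has independent centred increments, with covariance $(t-s)\,\mathrm{Id}$ over $[s,t]$. By Lévy's characterisation it is a standard Brownian motion.

Convergence of moments gives $\hat\Sigma_N^{-1/2}\Sigma_N\hat\Sigma_N^{-1/2}\to\mathrm{Id}$. Hence every limit point of $\Sigma_N^{-1/2}\hat\Sigma_N^{1/2}$ is orthogonal, which proves a). Part b) follows from (3.6). Finally $L(n)=n^{1/2+o(1)}$, so (3.4) and the Borel–Cantelli lemma give c). ∎

## 4 Properties of the environment

We use the lattice local limit theorem [6, §22] in the following form. On the coset in which $Y_n$ lies, its probabilities equal a constant multiple of the Gaussian density, up to an error $O(n^{-(d+1)/2})$.

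### 4.1 Random walk estimates

In the plane, the probability of avoiding a path is not bounded below. The next lemma replaces that bound.

**Lemma 4.1.** *Let $\Gamma$ be any space-time set with at most one point at each time. Let $\psi(n)$ be the probability that $Y$, started from any point, avoids $\Gamma$ during its first $n$ steps. Then $\psi(1)\ge c$ and $\psi(2n)\ge c\,\psi(n)$, where $c>0$ depends only on the law of $Y$.*

*Proof.* We first show that, from an initial law bounded by $1/W$ with $W\ge1$, the walk survives $n$ steps with probability at least
$$c\min(1,W/n)^C.\tag{4.1}$$
Call a law *$m$-spread* if it is bounded by $1/(4m)$. For $m\ge m_0$ there is a set of at least $16m^{d/2}$ displacements, each having $m$-step probability at least $cm^{-d/2}$. Let $Y'$ be the $m$-step bridge of $Y$ whose total displacement is uniform on this set. Its law is at most $C$ times that of $Y$.

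If $Y'$ starts from an $m$-spread law, its position stays $m$-spread. So it meets $\Gamma$ with probability at most $1/4$. Given that it does not, its endpoint is $2m$-spread. Thus the killed law of $Y$ after $m$ steps dominates $c$ times a $2m$-spread law. Iterating proves (4.1) for $W\ge4m_0$.

The steps of $Y$ take at least three values, and $|A+B|\ge|A|+|B|-1$ for finite subsets of $\mathbb Z^d$. So the number of sites reachable without meeting $\Gamma$ grows at every step. After $4m_0$ steps, the killed law from any point dominates $c$ times an $m_0$-spread law. This proves (4.1) in general.

Now put $\chi_n=\log(\psi(n)/\psi(2n))$. Suppose that $n\ge1+\chi_n$, and let $m=\lfloor n/(1+\chi_n)\rfloor$. Some window $[t-m,t]\subset[n,2n]$ satisfies $\psi(t-m)\le e\,\psi(t)$. The law at time $t$, given survival, is then bounded by $C/m$. By (4.1),
$$\psi(4n)\ge c\,(1+\chi_n)^{-C}\,\psi(2n).$$
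If $n<1+\chi_n$, the same follows from (4.1) with $W=1$. Hence $\chi_{2n}\le C+C\log(1+\chi_n)$, so $\chi_n$ is bounded along the powers of two. Monotonicity of $\psi$ completes the proof. ∎

Let $\mathsf q(s,x;t,y)$ be the probability that $Y$, started at $(s,x)$, is at $y$ at time $t$ and avoids $\Gamma$ at all times strictly in between. Split $[s,t]$ into three comparable parts and drop the constraint in the middle one. Applying Lemma 4.1 to $Y$ and to its time reversal gives
$$\mathsf q(s,x;t,y)\le\frac C{t-s}\sum_{y'}\mathsf q(s,x;t,y')\sum_{x'}\mathsf q(s,x';t,y).\tag{4.2}$$
The last sum is the survival probability of the reversed walk started at $(t,y)$.

### 4.2 The environment given a history

Given $\mathcal F_t$, the configuration at time $t$ consists of the following independent parts.

- The particles never seen form a Poisson process. Its intensity at $x$ is $\lambda$ times the probability that the reversed walk from $(t,x)$ avoids $\Gamma$.
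- Each seen particle $i$ has the law $\mu_{i,t}$ of $Y$, started at its last sighting and conditioned to avoid $\Gamma$ since then.

For deterministic $\Gamma$, this follows from the restriction and marking theorems for the Poisson process of trajectories. It remains true here because the probability of the coins and steps in a history depends on the environment only through the recorded counts.

At a non-blind time $t$, let $I_{i,t}$ indicate that particle $i$ is seen, and let $p_{i,t}$ be the conditional probability of this event. In formulas that involve $I_{i,t}$, the symbol $\mu_{i,t}$ denotes the law that $i$ has if it is *not* seen at time $t$.

We use the following inequality for $\ell^4$-valued martingales with $M_0=0$ and $q\ge2$:
$$\Big\|\,\big|\sup_t|M_t(\cdot)|\big|_4\Big\|_q\le C_q\Big\|\Big(\sum_t|M_t-M_{t-1}|_4^2\Big)^{1/2}\Big\|_q .\tag{4.3}$$
It combines the $\ell^4$-valued Doob inequality [20, §3.2] with Burkholder's inequality in 2-smooth spaces [22].

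*Proof of Lemma 3.1.* Let $m_t=\lambda+(\Pi\rho_{t-1})(\gamma_t)$. Given $\mathcal F_{t-1}$, the count $N_t(\gamma_t)$ has mean $m_t$ and is a sum of independent Poisson and Bernoulli variables.

At a blind time, $\rho_t=\Pi\rho_{t-1}$. At other times, let $U_t$ be the number of particles seen for the first time. Then
$$\rho_t-\Pi\rho_{t-1}=\big(U_t-E[U_t\mid\mathcal F_{t-1}]\big)\delta_{\gamma_t}+\sum_i(I_{i,t}-p_{i,t})(\delta_{\gamma_t}-\mu_{i,t}).$$
The terms on the right are conditionally independent and centred. By (4.3), the $\ell^4$ norm of their image under $\Pi^r$ has conditional $L^q$ norm at most $Cr^{-3/4}(1+m_t)^{1/2}$. A second application of (4.3) gives
$$\big\||\Pi^r\rho_t|_4\big\|_q\le|\Pi^{r+t}\rho_0|_4+C\Big(\sum_{u\le t}(r+t-u)^{-3/2}\,\|1+m_u\|_q\Big)^{1/2}.\tag{4.4}$$
Put $g(u)=1+VT^\beta u^{-1/4-\beta}$. Then $|\Pi^u\rho_0|_4\le C(g(u)-1)$ for $u\le4T$, and
$$\sum_{u\le t}(r+t-u)^{-3/2}g(u)\le Cr^{-1/2}g(r+t).$$
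Since $m_{t+1}\le\lambda+|\Pi\rho_t|_4$, the case $r=1$ of (4.4) yields $\|1+m_u\|_q\le Cg(u)$ by induction on $u$. The square root keeps the constant from growing. Substituting this bound in (4.4) proves the lemma. For the empty history, take $g\equiv1$. ∎

### 4.3 Few scales are crowded

Let $\mathcal B_k=[2^k,2^{k+1})\cap\mathbb Z$, which we call *level $k$*. For $k\ge1$ put
$$\omega_k=\sup_y\ \mathrm{Prob}\big(Y\text{ started at }(2^{k-1},y)\text{ meets }\Gamma\text{ during }\mathcal B_k\big).$$
This is a function of the coins and steps of the walker.

**Lemma 4.2.** *For $x\in(0,1)$ we have $\sum_kQ(\omega_k>x)\le\exp(Cx^{-2})$.*

*Proof.* For $d\ge3$ we have $\omega_k\le C2^{-k/2}$, so let $d=2$. For a time interval $J$, put
$$\mathrm{cap}(J)=\sum_y\mathrm{Prob}\big(Y\text{ started at }(s,y)\text{ meets }\Gamma\text{ during }J\big).$$
This does not depend on $s<\min J$. It is subadditive and at most $|J|$. By stationarity, $c_k=2^{-k}E_Q[\mathrm{cap}(\mathcal B_k)]$ is non-increasing and at most $1$.

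Let $n=2^k\ge\exp(Cx^{-2})$ and suppose that $\omega_k>x$. Start $Y$ at a point from which the hitting probability exceeds $x$. Let $\mathcal C$ be the event that $Y$ stays within $C\sqrt{n/x}$ of its mean until time $2n$. We choose $C$ so that $\mathcal C$ fails with probability at most $x/2$.

Cut $\mathcal B_k$ into $2^j\asymp1/x$ equal intervals, so that $Y$ meets $\Gamma$ in any given one with probability at most $x/20$. There are then two unions $J_1<J_2$ of such intervals, separated by one interval, in each of which $Y$ meets $\Gamma$ on $\mathcal C$ with probability at least $x/8$.

Let $t_2$ be the last time before $J_2$. Consider a space-time point at a time in $J_1$ and another at time $t_2$, both of which $Y$ can visit on $\mathcal C$. By the local limit theorem, the transition probability between them is at least $n^{-1}\exp(-Cx^{-2})$. On the other hand, the law of $Y_{t_2}$ is bounded by $C/n$. The strong Markov property now shows that $Y$ meets $\Gamma$ in both $J_1$ and $J_2$ with probability at least $\exp(-Cx^{-2})$.

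The law of $Y_{n-1}$ is also bounded by $C/n$. So the capacities of the $2^j$ intervals add up to at least $\mathrm{cap}(\mathcal B_k)+n\exp(-Cx^{-2})$. Taking expectations,
$$Q(\omega_k>x)\le\exp(Cx^{-2})\,(c_{k-j}-c_k).$$
The differences on the right sum to at most $j$, and only $O(x^{-2})$ values of $k$ were excluded. ∎

## 5 Regeneration of the walk

Fix $T$. We consider two systems, which are independent at time zero.

The *leader*, marked by the superscript 1, starts from $H_j$. We take $j$ so large that its coins and steps up to time $2T$ have a law within $1/T$ of $Q$.

The *follower*, marked by the superscript 2, starts from a random history $h$ that ends with $\ell$ blind times and satisfies
$$\big\|(r+\ell)^{1/4}\,|\Pi^r\rho_0|_4\big\|_{200}\le K\qquad(0\le r\le T).\tag{5.1}$$

At time $t$, a particle is *recent* if it was seen during $[1,t)$. Let $A_t$ be the number of particles seen at time $t$ that are not recent. Let $\pi^1_t$ and $\pi^2_t$ be its conditional laws in the two systems, each given its own history and the coin. At non-blind times both laws have full support.

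We define a joint law $\hat P$ with filtration $(\mathcal G_t)$ as follows. The leader evolves according to its own law. The follower copies the coins, the steps, the sightings of recent particles and the number $A_t$. It decides which of its particles make up $A_t$ according to its own conditional law given $A_t$. These particles are paired with those of the leader in random order. Put
$$Z_t=\prod_{u\le t}\frac{\pi^2_u(A_u)}{\pi^1_u(A_u)} .$$
By Section 4.2, recent particles have the same conditional laws in both systems, and they are independent of the other particles. Hence $Z$ is a $\hat P$-martingale. Moreover, if $s\le t$ and $f$ is a function of the follower's history at time $t$, then
$$\hat E\big[(Z_t/Z_s)\,f\mid\mathcal G_s\big]=E_h[f\mid\mathcal F_s].\tag{5.2}$$

**Proposition 5.1.** *For all $\eta>0$ and $K$ there are $\ell$ and $c_*>0$ with the following property. Fix $M\ge4$, let $D$ be the power of two in $(T/(2M),T/M]$, and put*
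$$G=\big\{Z_D/Z_s\ge c_*\sqrt{(s\vee1)/D}\ \text{ for all }0\le s\le D\big\}.$$
*Then, for all large $T$, uniformly over followers satisfying (5.1),*
$$\hat P(G^c)+\hat E\,|Z_T/Z_D-1|\le\eta .$$

We prove this in Section 6. It is essential that $\ell$ and $c_*$ do not depend on $M$.

*Proof of Theorem 3.2.* By Lemma 3.1, the history at any time $t\in I$, followed by $\ell$ blind times, satisfies (5.1) with a constant that depends only on $K$, $\delta$ and $\beta$. Apply Proposition 5.1 with this constant and with $\eta'=\eta/(2\log(1/\eta))$.

*One attempt.* For a given history of the follower, define $w_0=1$ and
$$w_s=\min\{w_{s-1}Z_s/Z_{s-1},\ s^{-1/2}\}\quad(s<D),\qquad w_s=c_*D^{-1/2}\,\mathbf 1_G\,Z_s/Z_D\quad(s\ge D).$$
The definition of $G$ ensures that $w_s\le w_{s-1}Z_s/Z_{s-1}$ for every $s$. Let $u_s$ be the density of the follower's marginal of $w_s\hat P$ with respect to its true law on $\mathcal F_s$. By (5.2),
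$$1=u_0\ge u_1\ge\cdots,\qquad u_s=u_D\ \ (s\ge D),\qquad E[u_s]\le s^{-1/2}\ \ (1\le s<D).$$

*Repeated attempts.* Put $r=\vartheta\sqrt D/(c_*\varepsilon^\ell)$, which is less than $1$ for large $T$. Run the true process and take independent uniform variables $\zeta_t$, $t\in I$.

Call $t\in I$ *idle* if no earlier attempt is alive at time $t$. An attempt starts at every idle time $t$ with $\zeta_t\le r$. It dies if one of the next $\ell$ times is not blind. After these times, it is alive at time $t+\ell+s$ precisely when $\zeta_t\le r\,u_s$, where $u$ is built from the history at time $t+\ell$. It *succeeds* if it is alive at time $t+\ell+D$. It then lives forever, so at most one attempt succeeds.

Let $\nu_t$ be the law of the first $t$ steps, restricted to the event that $t$ is idle, and let $b_t$ be its mass. The attempt at $t$ succeeds with probability at most $r\varepsilon^\ell c_*D^{-1/2}b_t=\vartheta b_t$. The probability that some undecided attempt is alive at time $t$ is at most
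$$r\,(\ell+2\sqrt D)\le\frac{3\vartheta D}{c_*\varepsilon^\ell}.$$
This is at most $\eta$ if $M$ is a large constant, since $\vartheta D=O(1/M)$. The required lower bound on $b_t$ follows. In turn it gives
$$\vartheta\sum_{t\in I}b_t\ge(1-\eta)\big(1-(1-\vartheta)^{|I|}\big)\ge1-2\eta .$$

On the event that the attempt at $t$ succeeds, the steps after time $t+\ell$ are those of the leader, weighted by $\mathbf 1_GZ_T/Z_D$. By Proposition 5.1, the law of the first $T$ steps restricted to this event is within $\vartheta(\eta'+1/T)$ of $\vartheta\,\nu_t\otimes\delta_{z_0}^{\otimes\ell}\otimes Q$. These errors sum to at most $\eta$. The probability that no attempt succeeds is therefore at most $3\eta$, and the theorem follows. ∎

## 6 Comparison of two conditioned environments

This section proves Proposition 5.1. We work under $\hat P$ and omit the superscript $*\in\{1,2\}$ in statements that hold for both systems. The *past* at time $t$ means $\mathcal G_{t-1}$ together with the coin at time $t$.

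We will choose constants $\mathsf m$, then $t_1=2^{k_1}$, then $\ell$, and finally $c_*$. By Lemma 3.1, all moments of $A_t$ and of its conditional mean are bounded, because the leader follows its true law.

### 6.1 A formula for the discrepancy

At a non-blind time $t$, put
$$\varphi_{s,t}(x)=\mathsf q(s,x;t,\gamma_t),\qquad e_t=|\varphi_{0,t}|_1,\qquad a_t=\sum_jj\,\pi_t(j)-\lambda e_t .$$
Thus $\lambda e_t$ is the mean that $A_t$ would have if the history at time zero were empty. At blind times these quantities are zero, and we use the convention $0/0=0$.

A particle is *old* if it was seen at or before time zero and has not been seen since. Sums over $i$ run over old particles. Put $\ell_1=0$ and $\ell_2=\ell$. Lemma 4.1 and (4.2) give
$$|\varphi_{s,t}|_1\le Ce_t,\qquad|\varphi_{s,t}|_\infty\le Ce_t/t\qquad(0\le s\le t/2),\tag{6.1}$$
$$p_{i,t}\le\frac{Ce_t}{t+\ell_*},\qquad|\mu_{i,t}|_\infty\le\frac C{1+t+\ell_*}.\tag{6.2}$$
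Let $\psi_{i,s,u}$ be the probability that $Y$, started from $\mu_{i,s}$ at time $s$, avoids $\Gamma$ during $(s,u]$. By Lemma 4.1, $\psi_{i,s,u}\ge c$ for $u\le4(s+\ell_*)$.

Consider the intensity at time $t$ of the particles not seen during $[1,t]$, as computed from the system's own history. Subtract the intensity they would have if the history at time zero were empty, and call the difference $\tilde\rho_t$. Then $\tilde\rho_0=\rho_0$, and $a_t=(\Pi\tilde\rho_{t-1})(\gamma_t)$ at non-blind times. By Section 4.2,
$$\tilde\rho_t=\Pi\tilde\rho_{t-1}-a_t\delta_{\gamma_t}+\sum_i(p_{i,t}-I_{i,t})\,\mu_{i,t}.$$
This identity holds for every history, hence also under $\hat P$. Its first two terms form one step of the walk killed on $\Gamma$. Iterate it as written up to time $s$, and with the killed kernel afterwards. For $s<t$ this gives
$$a_t=\Big\langle\Pi^s\rho_0-\sum_{u\le s}a_u\Pi^{s-u}\delta_{\gamma_u}+\sum_{u<t}\sum_i(p_{i,u}-I_{i,u})f_{i,u},\ \varphi_{s,t}\Big\rangle,\tag{6.3}$$
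where
$$f_{i,u}=\Pi^{s-u}\mu_{i,u}\quad(u\le s),\qquad f_{i,u}=\mu_{i,s}/\psi_{i,s,u}\quad(u>s).$$
The function $f_{i,u}$ is determined by the past at time $u$. If $u\le4(s+\ell_*)$, then $|f_{i,u}|_1\le C$ and $|f_{i,u}|_\infty\le C/(s+\ell_*)$.

Let $\hat p_{i,u}$ be the $\hat P$-conditional mean of $I_{i,u}$ given the past. For the leader, $\hat p_{i,u}=p_{i,u}$. For the follower, conditioning on $A_u$ gives
$$\mathfrak b_u:=\sum_i|\hat p_{i,u}-p_{i,u}|\le\sum_jj\,|\pi^1_u(j)-\pi^2_u(j)|.\tag{6.4}$$

### 6.2 The first steps

Let $\ell\ge t_1$, and apply (6.3) to the follower with $s=0$. Since $\sum_ip_{i,u}\le\lambda+|a^2_u|$, Gronwall's inequality gives
$$\max_{t<t_1}\frac{|a^2_t|}{e_t}\le C\Big(|\rho_0|_4+\ell^{-1}\sum_{u<t_1}(1+A_u)\Big).$$
By (5.1), the right side tends to zero in $L^{200}$ as $\ell\to\infty$ with $t_1$ fixed. This has two consequences when $\ell$ is large in terms of $t_1$.

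First, by (6.4), the variable
$$\mathcal E=\sum_{u<t_1}\big(|a^2_u|+\ell^{-1/2}\mathfrak b_u\big)$$
satisfies $\|\mathcal E\|_{200}\le1$.

Second, by (6.2) and Le Cam's inequality, $\pi^2_u$ is with high probability arbitrarily close to $\mathrm{Poi}(\lambda e_u)$ for all $u<t_1$. At non-blind times $e_u\ge c^{t_1}$, and the $A_u$ are tight. Since $\pi_u^1\le1$, there is $c_1>0$ such that
$$\hat P\big(Z_{t_1-1}/Z_s\ge c_1\text{ for all }s<t_1\big)\ge1-\eta/10 .\tag{6.5}$$

### 6.3 Comparison of one step

Call level $k$ *crowded* if $\omega_k>\omega_*$, where the constant $\omega_*$ is chosen in Section 6.4. Let $\tau$ be the first time $t\ge t_1$ at which one of the following holds:

- (i) more than $\mathsf m$ of the levels $k$ with $2^{k+1}\le t$ are crowded;
- (ii) $|a^1_t|+|a^2_t|>e_t\,t^{-1/3}$;
- (iii) $A_t>t^{1/10}$.

Let $\chi_t$ indicate that $t_1\le t\le\tau$ and that neither (i) nor (ii) holds at $t$. It is determined by the past. Put
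$$\Lambda_t=\frac{|a^1_t|+|a^2_t|}{e_t}+t^{-2/3}.$$

**Lemma 6.1.** *Let $t_1$ be large, let $t$ be non-blind and let $\chi_t=1$. Then $\pi_t(j)\le(Ce_t)^j/j!$ for all $j$, and*
$$\Big|\log\frac{\pi^2_t(j)}{\pi^1_t(j)}\Big|\le C(j+e_t)\Lambda_t\quad(j\le t^{1/10}),\qquad\mathfrak b_t\le Ce_t\Lambda_t .$$

*Proof.* The law $\pi_t$ is that of a Poisson variable, of mean $m'$ say, plus independent Bernoulli variables. Its mean is $m=\lambda e_t+a_t\asymp e_t$, and so $\pi_t(j)\le m^j/j!$. By (6.2), $p_{i,t}\le Cm/t$.

Put $y_i=p_{i,t}/(1-p_{i,t})$ and $\tilde m=m'+\sum_iy_i=m(1+O(1/t))$. The generating function of $\pi_t$ is $\pi_t(0)\,e^{m'z}\prod_i(1+y_iz)$. Hence $\pi_t(j)$ equals $\pi_t(0)\,\tilde m^j/j!$ times the probability that $j$ independent draws, with weights $m'$ and $(y_i)$, repeat no index $i$. This probability is $1-O(j^2/t)$. Also $\log\pi_t(0)=-m+O(e_t/t)$.

So for $j\le t^{1/10}$, the logarithm of the ratio of $\pi_t(j)$ to the $\mathrm{Poi}(\lambda e_t)$ probability of $j$ is $O((j+e_t)\Lambda_t)$. This gives the second assertion. The third follows from (6.4), since the values $j>t^{1/10}$ contribute $O(e_tt^{-10})$. ∎

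### 6.4 Stability of the discrepancy

Put $R_t=\sum_{u\le t}(|a^1_u|+|a^2_u|)$. Fix a level $k\le\log_2T$ and write $n=2^k$. We apply (6.3) with $s=n/2$ and $t\in\mathcal B_k$, $t\le\tau$. For the leader we do this when $k\ge1$, and for the follower when $k\ge k_1$. Split
$$p_{i,u}-I_{i,u}=(\hat p_{i,u}-I_{i,u})+(p_{i,u}-\hat p_{i,u}),$$
and sort the terms into two groups.

The first group consists of $\Pi^s\rho_0$, the martingale $\sum_{u,i}(\hat p_{i,u}-I_{i,u})f_{i,u}$, and the terms $(p_{i,u}-\hat p_{i,u})f_{i,u}$ with $u<t_1$. Let $F_k(x)$ be the sum of their absolute values at $x$, with the martingale replaced by its maximum over times up to $2n$.

The first term is controlled by Lemma 3.1 or (5.1). The martingale has increments whose $\ell^4$ norm is $O(n^{-3/4})$ in every $L^q$, so (4.3) applies to it. The last terms have total $\ell^4$ norm at most $C\mathcal En^{-1/4}$. Put $F^2_k=0$ for $k<k_1$. We conclude that
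$$\mathcal N_k=1+\mathcal E+n^{1/4}\big(|F^1_k|_4+|F^2_k|_4\big)\qquad\text{satisfies}\qquad\|\mathcal N_k\|_{200}\le C_K .$$

The second group consists of all remaining terms. The sum of their absolute values is non-decreasing in $t$. By Lemma 6.1, its $\ell^1$ norm is at most $C(R_{t-1}+\sqrt n)$.

Hölder's inequality and (6.1) now give
$$|a_t|\le Ce_t\big(\mathcal N_k\,n^{-1/2}+R_{t-1}/n\big).\tag{6.6}$$
The function $\sum_{t\in\mathcal B_k}\varphi_{s,t}$ is bounded by $\omega_k$ and has $\ell^1$ norm at most $n$. Hölder's inequality therefore also gives
$$\sum_{u\in\mathcal B_k,\ u\le t}|a_u|\le C\,\omega_k^{1/4}\big(\mathcal N_k\sqrt n+R_t\big).\tag{6.7}$$
The constants in (6.6) and (6.7) depend only on the model. At levels below $k_1$, the follower contributes at most $\mathcal E$ to $R$.

Put $x_k=2^{-k/2}R_{(2^{k+1}-1)\wedge\tau}$. The variable $x_0$ is bounded in $L^{200}$. By (6.6) and Gronwall's inequality,
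$$x_k\le C(x_{k-1}+\mathcal N_k).$$
Choose $\omega_*$ so that $2C\omega_*^{1/4}\le1/5$, with $C$ as in (6.7). Since $(5/4)/\sqrt2<0.9$, at a level that is not crowded we have
$$x_k\le0.9\,x_{k-1}+C\mathcal N_k .$$
Let $\mathcal M_k=\mathcal N_k+x_k$ if at most $\mathsf m$ levels below $k$ are crowded, and $\mathcal M_k=0$ otherwise. The two recursions yield
$$\|\mathcal M_k\|_{200}\le C_{K,\mathsf m},\tag{6.8}$$
uniformly in $k$, $t_1$ and $T$, provided that $\ell$ is large in terms of $t_1$.

We can now bound the probability of stopping. By Lemma 4.2, the expected number of crowded levels is bounded. So (i) occurs with probability at most $C/\mathsf m$. If $\tau\in\mathcal B_k$ is caused by (ii) and not by (i), then (6.6) gives $\mathcal M_k\ge c2^{k/6}$. By (6.8), the probabilities of these events are summable in $k$. The probabilities of (iii) are summable in $t$. Choosing first $\mathsf m$ and then $t_1$ large, we obtain
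$$\hat P(\tau\le T)\le\eta/10 .\tag{6.9}$$
Finally, multiplying (6.6) by (6.7) gives
$$\mathcal H_k:=\sum_{t\in\mathcal B_k}\chi_t\,e_t\Lambda_t^2\le C\big(\mathcal M_k^2\,\omega_k^{1/4}+2^{-k/3}\big).\tag{6.10}$$

### 6.5 Proof of Proposition 5.1

Put
$$l_t=\chi_t\,\mathbf 1_{A_t\le t^{1/10}}\,\log(Z_t/Z_{t-1}).$$
By Lemma 6.1, the conditional $q$-th absolute moment of $l_t$ is at most $C_q\chi_te_t\Lambda_t^q$ for $q\ge2$. The ratio $Z_t/Z_{t-1}$ has conditional mean one. Expanding the logarithm therefore shows that the conditional mean of $l_t$ is $O(\chi_te_t\Lambda_t^2)$.

Let $\mathcal Y_k$ be the maximum of $|\sum l_t|$ over the subintervals of $\mathcal B_k$. The Burkholder–Rosenthal inequality, (6.8) and (6.10) give
$$\|\mathcal Y_k\|_{48}\le C\big(\|\mathcal H_k\|_{48}+\|\mathcal H_k^{1/2}\|_{48}+2^{-k/6}\big)\le C\big(\|\omega_k^{1/8}\|_{96}+2^{-k/6}\big).\tag{6.11}$$

Consider $w\ge3$ consecutive levels, setting $\mathcal Y_k=0$ for $k<k_1$. For any $x\in(0,1)$, Hölder's inequality and Lemma 4.2 give
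$$\sum_k\|\omega_k^{1/8}\|_{96}\le w\,x^{1/8}+w^{95/96}\big(1+\exp(Cx^{-2})\big)^{1/96}.$$
With $x=(\log w)^{-1/3}$, the right side is at most $Cw(\log w)^{-1/24}$. Markov's inequality and (6.11) then yield
$$\hat P\Big(\sum_k\mathcal Y_k>w/10\Big)\le C(\log w)^{-2}.$$
This is summable over $w=2^j$. Apply it to the windows of levels that end at $\log_2D$. There is a constant $C_2$, independent of $D$ and $T$, such that with probability at least $1-\eta/10$,
$$\sum_{k=\log_2D-w+1}^{\log_2D}\mathcal Y_k\le w/5+C_2\qquad\text{for all }w\ge1 .$$
Since $1/5<(\log2)/2$, on this event and on $\{\tau>T\}$ we have
$$Z_D/Z_s\ge c\sqrt{s/D}\qquad(t_1-1\le s\le D).$$
Together with (6.5) and (6.9), this gives $\hat P(G^c)\le3\eta/10$ for some $c_*$ that does not depend on $M$ or $T$.

The interval $(D,T]$ meets at most $\log_2M+3$ levels. By Lemma 4.2 and (6.11), $\mathcal Y_k$ tends to zero in probability at each of them as $T\to\infty$. Since $\hat E[Z_T/Z_D]=1$,
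$$\hat E\,|Z_T/Z_D-1|=2\,\hat E\,(1-Z_T/Z_D)^+\le2\hat P(\tau\le T)+o(1)\le\eta/5+o(1).$$
This completes the proof. ∎

## References

[1] S. Armstrong, A. Bou-Rabee, T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.

[2] L. Avena, P. Thomann. Continuity and anomalous fluctuations in random walks in dynamic random environments: numerics, phase diagrams and conjectures. *J. Stat. Phys.* 147 (2012).

[3] H. Berbee. Chains with infinite connections: uniqueness and Markov representation. *Probab. Theory Related Fields* 76 (1987).

[4] S. A. Bethuelsen, F. Völlering. Limit laws for random walks in a dynamic path-cone mixing random environment. arXiv:2303.06756.

[5] S. A. Bethuelsen, F. Völlering. Random walks on random walks: non-perturbative results in high dimensions. arXiv:2411.13926.

[6] R. N. Bhattacharya, R. Ranga Rao. *Normal Approximation and Asymptotic Expansions.* Wiley, 1976.

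[7] O. Blondel, M. Hilário, R. dos Santos, V. Sidoravicius, A. Teixeira. Random walk on random walks: higher dimensions. *Electron. J. Probab.* 24 (2019).

[8] O. Blondel, M. Hilário, R. dos Santos, V. Sidoravicius, A. Teixeira. Random walk on random walks: low densities. *Ann. Appl. Probab.* 30 (2020).

[9] X. Bressaud, R. Fernández, A. Galves. Decay of correlations for non Hölderian dynamics. A coupling approach. *Electron. J. Probab.* 4 (1999).

[10] G. Cannizzaro, L. Haunschmid-Sibitz, F. Toninelli. $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2d GFF. *Ann. Probab.* 50 (2022).

[11] F. Comets, O. Zeitouni. A law of large numbers for random walks in random mixing environments. *Ann. Probab.* 32 (2004).

[12] G. Conchon-Kerjan, D. Kious, P.-F. Rodriguez. Sharp threshold for the ballisticity of the random walk on the exclusion process. Preprint, 2024.

[13] G. Conchon-Kerjan, T. Palaniappan. Law of large numbers for a random walk on dynamic environments with drift. arXiv:2605.26869.

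[14] J. T. Cox, D. Griffeath. Large deviations for Poisson systems of independent random walks. *Z. Wahrsch. Verw. Gebiete* 66 (1984).

[15] G. L. Feltes, H. Weber. Brownian particle in the curl of 2-d stochastic heat equations. arXiv:2211.02194.

[16] M. Hilário, F. den Hollander, R. dos Santos, V. Sidoravicius, A. Teixeira. Random walk on random walks. *Electron. J. Probab.* 20 (2015).

[17] M. Hilário, D. Kious, A. Teixeira. Random walk on the simple symmetric exclusion process. *Comm. Math. Phys.* 379 (2020).

[18] F. den Hollander, H. Kesten, V. Sidoravicius. Random walk in a high density dynamic random environment. *Indag. Math.* 25 (2014).

[19] F. Huveneers. Response to a small external force and fluctuations of a passive particle in a one-dimensional diffusive environment. *Phys. Rev. E* 97 (2018).

[20] T. Hytönen, J. van Neerven, M. Veraar, L. Weis. *Analysis in Banach Spaces, Volume I.* Springer, 2016.

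[21] E. Nummelin. A splitting technique for Harris recurrent Markov chains. *Z. Wahrsch. Verw. Gebiete* 43 (1978).

[22] I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. *Ann. Probab.* 22 (1994).
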